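\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{An almost polynomial bound on the automorphism groups of distance-regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kivva proved that a primitive distance-regular graph of bounded diameter $d\geq 3$ has linear motion or is geometric with bounded smallest eigenvalue. We obtain a dichotomy of the same shape for the order of the automorphism group. Fix $d\geq 3$ and $\varepsilon>0$. A primitive distance-regular graph of diameter $d$ and degree $k$ on $n$ vertices has at most $n^{O(\log\log n)}$ automorphisms, and its abelian groups of automorphisms have order $n^{O(1)}$, unless it is geometric with smallest eigenvalue at least $-k^{\varepsilon}$. No transitivity is assumed.

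The same bounds hold for strongly regular graphs of degree at most $n^{1-\varepsilon}$, apart from Steiner and Latin square graphs with smallest eigenvalue at least $-k^{\varepsilon}$. For these graphs they replace the bound $n^{O(\log n)}$ from the recent solution of Babai's conjecture. One ingredient is a power-saving bound on the nontrivial eigenvalues of a non-bipartite distance-regular graph in terms of the number of triangles on an edge.
\end{abstract}

\section{Introduction}

We study how many automorphisms a distance-regular graph can have. Throughout, $n$, $k$ and $d$ are the number of vertices, the degree and the diameter. Two vertices at distance $1$ have $\lambda$ common neighbors, and two vertices at distance $2$ have $\mu$. Logarithms are binary unless a base is shown.

\subsection{Main results: Order of the automorphism group}

A \emph{base} of a permutation group is a set of points whose pointwise stabilizer is trivial. A group of degree $n$ with a base of size $b$ has order at most $n^b$. Using the classification of finite simple groups (CFSG), Cameron \cite{Cameron} showed that large primitive groups come in two tiers. Apart from groups built from the action of $S_m$ on subsets, their order is quasipolynomial. If affine groups and groups built from classical groups acting on subspaces are also set aside, the order drops to $n^{O(\log\log n)}$. For almost simple groups Liebeck \cite{Liebeck} improved the second bound to a polynomial one.

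Babai \cite{Babai1,Babai2} proposed to derive bounds of this kind from combinatorial regularity alone. For strongly regular graphs the first tier has just been reached. Dbouk, Germany, Mouawad and Najem \cite{DGMN} and, independently, Novotn\'y \cite{Novotny} proved the bound $n^{O(\log n)}$, with the known exceptions.

For $d\geq3$ most work has concerned the \emph{motion}, the least number of vertices moved by a non-identity automorphism. Kivva \cite{Kivva1,Kivva2} proved that primitive distance-regular graphs of bounded diameter, other than Johnson and Hamming graphs, have linear motion. Pyber and Skresanov \cite{PS} made the dependence on $d$ polynomial. They deduced a quasipolynomial bound on the order when the group is transitive on edges and on pairs at distance $2$. Without transitivity, Sun and Wilmes \cite{SW} give the bound $\exp(n^{1/3}(\log n)^{O(1)})$.

Our main result is a counterpart of Cameron's second tier.

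\begin{theorem}\label{thm:primitive}
For every $d\geq 3$ and $\varepsilon>0$ there is a constant $C$ such that every primitive distance-regular graph $X$ of diameter $d$ satisfies one of the following.
\begin{enumerate}
\item $\Aut(X)$ has a base of size at most $C\log\log n$, so $|\Aut(X)|\leq n^{C\log\log n}$, and every abelian subgroup of $\Aut(X)$ has order at most $n^C$.
\item $X$ is geometric with smallest eigenvalue at least $-k^{\varepsilon}$.
\end{enumerate}
\end{theorem}

We derive it from a statement that needs no primitivity and includes diameter $2$.

\begin{theorem}\label{thm:general}
For every $d\geq 2$ and $\varepsilon>0$ there is a constant $C$ with the following property. Let $X$ be a non-bipartite distance-regular graph of diameter $d$ with $\lambda\leq k^{1-\varepsilon}$. Then
\begin{enumerate}
\item every abelian subgroup of $\Aut(X)$ has order at most $n^C$;
\item $\Aut(X)$ has a base of size at most $C\log\log n$.
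\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:srg}
For every $\varepsilon>0$ there is a constant $C$ such that both conclusions of Theorem~\ref{thm:general} hold for every connected strongly regular graph with $k\leq n^{1-\varepsilon}$, unless it is a Steiner graph or a Latin square graph with smallest eigenvalue at least $-k^{\varepsilon}$.
\end{theorem}

For projective planes, bases of size $O(\log\log n)$ go back to Miller \cite{Miller}. His argument uses the fact that two points determine a line. A general distance-regular graph has no such operation.

\begin{remark}
Exceptions are unavoidable. For fixed $q$ and $d$, the Grassmann graph $J_q(m,d)$ has abelian groups of automorphisms of order $n^{\Omega(\log n)}$. Letting $q$ grow with $m$ fixed shows that $C$ must depend on $\varepsilon$. The symplectic graphs over $\mathbb F_2$ show that Theorem~\ref{thm:srg} needs a bound on $k$.

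We do not classify the geometric graphs in Theorem~\ref{thm:primitive}. For bounded smallest eigenvalue and $\mu\geq2$, Koolen and Bang \cite{KB} conjectured that all but finitely many are Johnson, Hamming, Grassmann or bilinear forms graphs; see also \cite{LK}. We also leave open whether the factor $\log\log n$ can be removed, and our proof gives no explicit value of $C$. The CFSG is used only to pass from solvable subgroups to the whole group.
\end{remark}

\subsection{Main results: Eigenvalues and intersection numbers}

Let $\xi$ be the largest absolute value of an eigenvalue of $X$ other than $k$. Kivva \cite{Kivva1} showed that $\xi/k$ is bounded away from $1$ when $d$ is bounded and one distance dominates. We need $\xi/k$ to be a negative power of $k$.

\begin{theorem}\label{thm:gap}
Every non-bipartite distance-regular graph of diameter $d\geq2$ satisfies
\[ \xi\leq 12k\left(\frac{\lambda+1}{k}\right)^{1/(2d)}. \]
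\end{theorem}

It follows that under the assumptions of Theorem~\ref{thm:general} the motion is $n-O(n^{1-\alpha})$ for some $\alpha=\alpha(d,\varepsilon)>0$. We also need a power-saving form, for primitive graphs, of the finiteness results on dense distance-regular graphs in \cite{KP,PKM}.

\begin{theorem}\label{thm:mu}
For every $d\geq3$ there is $\varepsilon_d>0$ such that every primitive distance-regular graph of diameter $d$ has $\mu\leq k^{1-\varepsilon_d}$.
\end{theorem}

\subsection{The main tools}

Babai \cite{Babai2} observed that for quasipolynomial bounds it is enough to treat elementary abelian groups. Our proof also begins with an abelian group $H$. Large motion alone does not bound $|H|$: there are abelian groups of degree $n$ and order $\exp(\Omega(n^{1/4}))$ whose non-identity elements fix only $n^{3/4+o(1)}$ points \cite[Theorem 1.4]{DGMN}.

To a vertex $x$ we attach the group $W_x$ of characters of $H$ that are trivial on the stabilizer of $x$. In an extremal counterexample, the groups attached to any bounded number of random vertices are almost independent. We then proceed in three steps.

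\emph{Splitting.} Let $y,z$ be a typical pair and let $x$ follow $y$ on a geodesic to $z$. Then $W_x$ is almost the direct sum of $W_x\cap W_y$ and $W_x\cap W_z$.

\emph{Branching.} As $x$ varies with $y,z$ fixed, $W_x$ takes $n^{\Omega(1)}$ substantially different values.

\emph{Growth.} Walk from a vertex, taking one step towards each of $J$ random vertices in turn. By splitting, the final vertex determines the groups met along the way. By branching, there are $n^{\Omega(J)}$ possibilities for them. For large $J$ this exceeds the number of vertices.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects standard facts. Theorems~\ref{thm:gap} and~\ref{thm:mu} are proved in Section~\ref{sec:gap}. Section~\ref{sec:abelian} treats abelian groups. In Section~\ref{sec:full} we pass to the full group and prove Theorems~\ref{thm:primitive}--\ref{thm:srg}.

\section{Preliminaries}\label{sec:prelim}

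Our general references are \cite{BCN,DKT}.

\subsection{Distance-regular graphs}

Let $X$ be a connected graph with vertex set $V$ and diameter $d\geq2$. Write $N_i(x)$ for the set of vertices at distance $i$ from $x$, and $N(x)=N_1(x)$. The graph is \emph{distance-regular} if every $y\in N_i(x)$ has $c_i$, $a_i$ and $b_i$ neighbors in $N_{i-1}(x)$, $N_i(x)$ and $N_{i+1}(x)$, where these numbers depend only on $i$. Then $|N_i(x)\cap N_j(y)|$ depends only on $i$, $j$ and $\dist(x,y)$. The $b_i$ are non-increasing, the $c_i$ are non-decreasing, and $c_i\leq b_j$ for $i+j\leq d$. The numbers $k_i=|N_i(x)|$ satisfy $k_ib_i=k_{i+1}c_{i+1}$. We have $\lambda=a_1$ and $\mu=c_2$. The graph is \emph{primitive} if its distance-$i$ graph is connected for each $1\leq i\leq d$.

\subsection{Eigenvalues}

Let $A_i$ be the distance-$i$ matrix and $A=A_1$. There are $d$ \emph{nontrivial} eigenvalues $\theta_1>\dots>\theta_d$ of $A$ besides $k$. On the eigenspace of $\theta$, the matrix $A_i/k_i$ acts as a scalar $u_i=u_i(\theta)$, where
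\begin{equation}\label{eq:rec}
u_0=1,\qquad u_1=\theta/k,\qquad c_iu_{i-1}+a_iu_i+b_iu_{i+1}=\theta u_i.
\end{equation}
If $\theta$ is nontrivial, its eigenspace contains unit vectors $\hat x$, $x\in V$, with $\ip{\hat x}{\hat y}=u_{\dist(x,y)}$, $\sum_x\hat x=0$ and $\sum_{x\in N(y)}\hat x=\theta\hat y$.

The nontrivial eigenvalues are those of the symmetric tridiagonal matrix $T$ with diagonal entries $k-b_i-c_{i+1}$, $0\leq i<d$, and off-diagonal entries $\sqrt{b_ic_i}$, $1\leq i<d$ \cite[Section 4.1B]{BCN}. Hence, for $i<d$,
\begin{equation}\label{eq:entries}
|k-b_i-c_{i+1}|\leq\xi,\qquad b_ic_i\leq\xi^2,\qquad |\lambda+1-\mu|\leq\xi.
\end{equation}

Put $\xi_j=\max_{\theta\neq k}|u_j(\theta)|$. Let $e_x$, $x\in V$, be vectors of norm at most $1$ in a Euclidean space. Expanding each coordinate in eigenvectors gives the mixing inequality
\begin{equation}\label{eq:mixing}
\E_{\dist(x,y)=j}\ip{e_x}{e_y}\leq \E_{x,y\in V}\ip{e_x}{e_y}+\xi_j.
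\end{equation}

\begin{lemma}[Babai {\cite[Proposition 12]{Babai1}}]\label{lem:babai}
A non-identity automorphism of $X$ fixes at most $n(\xi+\max(\lambda,\mu))/k$ vertices.
\end{lemma}

\subsection{Geometric distance-regular graphs}

The graph $X$ is \emph{geometric} if its edges can be partitioned into cliques of size $1-k/\theta_d$. We use a consequence of a theorem of Metsch; see \cite[Proposition 9.9]{DKT} and its restatement in \cite[Section 2.4]{Kivva1}.

\begin{proposition}\label{prop:metsch}
Let $m\geq 2$ be an integer with $(m-1)(\lambda+1)<k\leq m(\lambda+1)$. If $\lambda\geq\frac12m(m+1)\mu$, then $X$ is geometric with smallest eigenvalue $-m$.
\end{proposition}

\section{Eigenvalues and intersection numbers}\label{sec:gap}

\subsection{A power-saving eigenvalue bound}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\theta$ be a nontrivial eigenvalue and $r=\theta/k$. We first note that $\arccos|r|\geq\pi/(2d+1)$. If $r\geq0$, this holds because some two of the vectors $\hat x$ form an obtuse angle. If $r<0$, take an odd cycle $x_0,x_1,\dots$ of length at most $2d+1$. The vectors $(-1)^i\hat x_i$ lead from $\hat x_0$ to $-\hat x_0$ in steps of angle $\arccos|r|$. Thus
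\begin{equation}\label{eq:weakgap}
1-|r|\geq 2/(2d+1)^2.
\end{equation}

Fix $y$ and put $e_x=\hat x-r\hat y$ for $x\in N(y)$. These vectors have norm at most $1$ and sum to zero. In a row of their Gram matrix, all but $\lambda+1$ entries equal $u_2-r^2$. The row sums to zero, so the absolute values of its entries sum to at most $2(\lambda+1)$. Therefore $\sum_x\ip{e_x}{\hat z}^2\leq2(\lambda+1)$ for every vertex $z$. For $z\in N_i(y)$ this reads
\begin{equation}\label{eq:bessel}
c_i(u_{i-1}-ru_i)^2+a_i(1-r)^2u_i^2+b_i(u_{i+1}-ru_i)^2\leq2(\lambda+1).
\end{equation}

Let $s=2\sqrt{(\lambda+1)/k}$, and let $j\geq1$ be the first index with $b_j<k/2$. By \eqref{eq:bessel}, $|u_{i+1}-ru_i|\leq s$ for $i<j$. So $|u_i-r^i|\leq is$ for $i\leq j$. One of $a_j,c_j$ is at least $k/4$, so one of $(1-r)|u_j|$ and $|u_{j-1}-ru_j|$ is at most $\sqrt2s$. In both cases
\[ |r|^d(1-|r|)\leq(2d+1)s. \]
With \eqref{eq:weakgap} this gives $|r|^d\leq(2d+1)^3\sqrt{(\lambda+1)/k}$. Finally, $(2d+1)^{3/d}<12$.
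\end{proof}

\subsection{Primitive graphs are sparse}

\begin{proof}[Proof of Theorem~\ref{thm:mu}]
Suppose that $\mu=k^{1-o(1)}$ along a sequence of primitive graphs of diameter $d$. Since $\mu<k$, we have $k\to\infty$. Since $k_{i+1}\leq k_ik/\mu$ for $i\geq1$, we have $n=k^{1+o(1)}$.

Let $\theta$ be a nontrivial eigenvalue of multiplicity $f$. By primitivity the vectors $\hat x$ are distinct. They form a spherical set with at most $d$ distances, so $n\leq\binom{f+d}{d}\leq(f+1)^d$ by the absolute bound \cite{DGS}. Also $f\theta^2\leq\operatorname{tr}A^2=nk$. Hence
\[ \xi\leq k^{1-1/(2d)+o(1)}. \]
If $d\geq4$, then $b_2\geq c_2$ and \eqref{eq:entries} gives $\xi\geq\mu$, a contradiction.

Let $d=3$. The matrix $T+I$ has eigenvalues $x_i=\theta_i+1$ and diagonal $(0,g,q)$, where $|g|\leq\xi+1$ and $q=a_3-b_2+1$. Deleting its middle row and column shows, by interlacing, that $|x_2|\leq|q|$. Summing its principal $2\times2$ minors gives
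\begin{equation}\label{eq:minors}
b_2\mu=gq-b_1-x_2(x_1+x_3)-x_1x_3\leq3(\xi+1)|q|+|x_1x_3|.
\end{equation}
Here $k_3=k_2b_2/c_3\leq k^{o(1)}b_2$, so $|q|\leq k_3+b_2\leq k^{o(1)}b_2$. The fundamental bound of Juri\v si\'c, Koolen and Terwilliger \cite{JKT} states that
\[ \Big(\theta_1+\frac{k}{\lambda+1}\Big)\Big(\theta_3+\frac{k}{\lambda+1}\Big)\geq-\frac{k\lambda b_1}{(\lambda+1)^2}. \]
As $\lambda+1\geq\mu-\xi=k^{1-o(1)}$ and $\theta_3<0<\theta_1$, it yields $|x_1x_3|\leq k^{1+o(1)}$. Now \eqref{eq:minors} gives $b_2=k^{o(1)}$, and so $k_3=k^{o(1)}$. But the distance-$3$ graph is connected and has at most four distinct eigenvalues. So its diameter is at most $3$, and $n\leq(k_3+1)^3=k^{o(1)}$, a contradiction.
\end{proof}

\subsection{Edges among the first steps of geodesics}

For $y,z$ at distance $t\geq2$ put $C(y,z)=N(y)\cap N_{t-1}(z)$, a set of size $c_t$. For $t=2$ the next lemma is essentially a count used by Babai and Wilmes \cite{BW}.

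\begin{lemma}\label{lem:triangle}
Let $x,x'$ be adjacent. At most $k_{t-1}c_t$ pairs $(y,z)$ at distance $t$ satisfy $x,x'\in C(y,z)$.
\end{lemma}
\begin{proof}
Let $y$ be a common neighbor of $x$ and $x'$. The set $N_{t-1}(x)$ meets $N_t(y)$ and $N_t(x')$ in equally many vertices. Removing the vertices that lie in all three sets, we get
\[ |N_{t-1}(x)\cap N_t(y)\cap N_{t-1}(x')|=|N_{t-1}(x)\cap N_t(x')\cap N_{t-1}(y)|. \]
Sum over $y$. The left side counts the pairs in question. The right side counts pairs with $z\in N_{t-1}(x)\cap N_t(x')$ and $y\in C(x',z)$, of which there are at most $k_{t-1}c_t$.
\end{proof}

\section{Abelian groups of automorphisms}\label{sec:abelian}

In this section we prove part 1 of Theorem~\ref{thm:general}. Fix $d$ and $\varepsilon$, let $\mathcal X$ be the class of graphs in that theorem, and suppose that part 1 fails.

\subsection{An extremal counterexample}

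Call a real number $h$ \emph{attainable} if for every $\tau>0$ there are $X\in\mathcal X$ and an abelian group $H\leq\Aut(X)$ such that $|H|\geq n^{1/\tau}$ and at least $n^{1-\tau}$ vertices lie in $H$-orbits of size at most $n^{h+\tau}$. By our assumption $1$ is attainable. The attainable numbers form a closed subset of $[0,\infty)$. Let $h$ be the least one, and take a sequence of pairs $(X,H)$ witnessing it with $\tau\to0$. Then $n\to\infty$, since $|H|\leq n^n$.

All asymptotic notation refers to this sequence, and inequalities are claimed for large $n$. A probability or proportion is \emph{negligible} if it is at most $n^{-a}$ for some constant $a>0$.

By the pigeonhole principle there is $L\leq n^{h+o(1)}$ such that
\[ V_0=\{x\in V: L\leq|x^H|<2L\}\quad\text{has density}\quad\sigma=|V_0|/n=n^{-o(1)}. \]
Let $W_x$ be the group of characters of $H$ that are trivial on the stabilizer $H_x$. We write character groups additively. The group $W_x$ depends only on the orbit $x^H$, and $|W_x|=|x^H|$. If $B$ is the pointwise stabilizer of $z_1,\dots,z_J$ in $H$, then by duality
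\begin{equation}\label{eq:orbit}
|x^B|=\frac{|W_x|}{|W_x\cap(W_{z_1}+\dots+W_{z_J})|}.
\end{equation}
We put $w(x,y)=|W_x\cap W_y|$, so that $|x^{H_y}|=|W_x|/w(x,y)$.

\begin{lemma}[Independence]\label{lem:ind}
Fix $J\geq1$ and $\delta>0$. There is $a>0$ such that, for all vertices $z_1,\dots,z_J$, at most $n^{1-a}$ vertices $x\in V_0$ satisfy $|W_x\cap(W_{z_1}+\dots+W_{z_J})|>n^\delta$.
\end{lemma}
\begin{proof}
By \eqref{eq:orbit} these vertices have $B$-orbits of size at most $2Ln^{-\delta}\leq n^{h-\delta/2}$. Moreover $\log_n|B|\geq\log_n|H|-J\to\infty$. The claim follows because $h-\delta/2$ is not attainable.
\end{proof}

\subsection{The typical distance}

We have $n\leq k^{d+1}$. By Theorem~\ref{thm:gap} and \eqref{eq:entries}, the ratios $\lambda/k$, $\xi/k$ and $\mu/k$ are negligible. Pass to a subsequence on which every $\log_n(k/c_i)$ converges. Let $t\geq2$ be the largest index for which the limit is positive. Put
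\[ R(x)=N_{t-1}(x),\qquad K=k_{t-1},\qquad c=c_t,\qquad p=\frac ck,\qquad \eta=\frac{k-b_{t-1}+c}{k}. \]
By \eqref{eq:entries}, $k-b_{t-1}\leq c+\xi$. So there is a constant $0<\alpha<1$ with
\[ \xi/k\leq n^{-\alpha},\qquad \max(\lambda,\mu)/k\leq\eta\leq n^{-\alpha}. \]
We have $k_i\leq k_{i+1}$ for $i<t$, and $k_{i+1}\leq n^{o(1)}k_i$ for $t\leq i<d$. Also $k_tc=Kb_{t-1}$. Hence
\begin{equation}\label{eq:kt}
k_t=n^{1-o(1)},\qquad k_tc\leq kK\leq2k_tc.
\end{equation}
From \eqref{eq:rec} and $|u_i|\leq1$ we get $|u_{i+1}|\leq(\xi+k-b_i)/b_i$. Thus
\begin{equation}\label{eq:xij}
\xi_j\leq4n^{-\alpha}\qquad\text{for }1\leq j\leq t.
\end{equation}
By Lemma~\ref{lem:babai} and the orbit counting lemma, $H$ has at most $1+2n^{1-\alpha}$ orbits. At least $\sigma n/(2L)$ of them lie in $V_0$, so
\begin{equation}\label{eq:L}
L\geq n^{\alpha-o(1)}.
\end{equation}
Using Lemma~\ref{lem:ind}, fix a constant $0<\beta\leq\alpha/3$ such that
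\begin{equation}\label{eq:beta}
|\{v\in V_0:w(x,v)>n^{\alpha/2}\}|\leq n^{1-\beta}\qquad\text{for every }x\in V.
\end{equation}

Call $x$ \emph{balanced} if the density of $V_0$ in each of $N(x)$ and $R(x)$ differs from $\sigma$ by at most $n^{-\alpha/2}$. By \eqref{eq:xij} and Chebyshev's inequality, the proportion of unbalanced vertices is negligible.

A \emph{random triple} $(y,x,z)$ consists of a uniform vertex $x$ and independent uniform vertices $y\in N(x)$ and $z\in R(x)$. It lies in $V_0^3$ with probability $(1+o(1))\sigma^3=n^{-o(1)}$. We say that \emph{almost every triple} has a property if the probability of lying in $V_0^3$ and lacking the property is negligible.

The probability that $\dist(y,z)\neq t$ is at most $\eta$. Given $y$, each vertex of $N_t(y)$ occurs as $z$ with probability $c/(kK)\leq1/k_t$, and the same holds with $y$ and $z$ interchanged. By \eqref{eq:kt} and Lemma~\ref{lem:ind}, for every fixed $\delta>0$ almost every triple satisfies
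\begin{equation}\label{eq:G1}
\dist(y,z)=t,\qquad w(y,z)\leq n^\delta,\qquad\text{and hence}\qquad w(x,y)w(x,z)\leq n^\delta|W_x|.
\end{equation}

\subsection{Overlaps of spheres}

Let $\varphi_x=K^{-1/2}\mathbf 1_{R(x)}\in\mathbb R^V$. For $\dist(x,x')=i$ put $\eta_i=\ip{\varphi_x}{\varphi_{x'}}\geq0$. Note that $\eta_0=1$.

\begin{lemma}\label{lem:overlap}
We have $\eta_1\leq\eta\leq\eta_1+2p$ and $\eta_2\leq2\eta_1^2+4p$. Moreover, $\eta_i\leq2d\eta$ for all $i\geq1$.
\end{lemma}
\begin{proof}
Double counting gives $\eta_1=a_{t-1}/k$, and $\eta k=a_{t-1}+c_{t-1}+c$. This proves the first claim. Since $A$ commutes with $A_{t-1}$,
\[ kb_1\eta_2\leq\sum_v(A^2)_{xv}\ip{\varphi_x}{\varphi_v}=\|A\varphi_x\|^2=c_{t-1}b_{t-2}+a_{t-1}^2+b_{t-1}c. \]
As $b_1\geq k/2$, the second claim follows.

For the third, let $x'\neq x$ and run a simple random walk of length $t-1$ from $x$. With probability at least $1-d\eta\geq1/2$ it ends in $R(x)$, and then its end is uniform in $R(x)$. Suppose it ends in $R(x')$. Then some step goes from $N_t(x')$ to $R(x')$, or starts at distance less than $t$ from $x'$ and fails to increase that distance. Each step is of this kind with probability at most $\eta$. So $\eta_i/2\leq d\eta$.
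\end{proof}

Let $\Pi$ be the orthogonal projection of $\mathbb R^V$ that averages over $H$-orbits. Put
\[ \kappa(x)=\|\Pi\varphi_x\|^2=\E_{g\in H}\ip{\varphi_x}{\varphi_{x^g}}=\E_{z\in R(x)}\frac{|z^H\cap R(x)|}{|z^H|}. \]
For $z\in R(x)$ we have $z^{H_x}\subseteq R(x)$. So for $x\in V_0$,
\begin{equation}\label{eq:harmonic}
\E_{z\in R(x)}\frac1{w(x,z)}\leq\kappa(x)\leq\frac1L+2d\eta,\qquad\quad \E_{y\in N(x)}\frac1{w(x,y)}\leq\frac1L+\eta.
\end{equation}
The last inequality is the same computation with $N$ in place of $R$.

\begin{lemma}\label{lem:kappa}
Every $x\in V_0$ has $\kappa(x)\leq(2d+1)\eta$. If $x$ is also balanced, then $\kappa(x)\geq n^{\beta-o(1)}p$.
\end{lemma}
\begin{proof}
By \eqref{eq:L}, \eqref{eq:G1}, \eqref{eq:harmonic} and Markov's inequality, almost every triple satisfies
\[ w(x,y)\geq n^{\alpha/2},\qquad w(x,z)\geq\frac{n^{-\alpha/10}}{1/L+2d\eta},\qquad w(x,y)w(x,z)\leq2Ln^{\alpha/10}. \]
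In particular some triple does. Hence $1+2d\eta L\geq n^{3\alpha/10}/2$. So $1/L\leq\eta$, which gives the upper bound.

Let $x\in V_0$ be balanced, and let $Z=\{z\in R(x)\cap V_0:w(x,z)>n^{\alpha/2}\}$. By \eqref{eq:harmonic}, $|Z|\geq\sigma K/2$. The function $\Pi\mathbf 1_Z$ has sum $|Z|$ and squared norm at most $K\kappa(x)$. Its support $Z^H$ has size at most $n^{1-\beta}$ by \eqref{eq:beta}. The Cauchy--Schwarz inequality gives $\kappa(x)\geq\sigma^2n^{\beta}K/(4n)$. Finally, $K/n=n^{o(1)}p$ by \eqref{eq:kt}.
\end{proof}

\subsection{Splitting}

For a set or a probability distribution $S$ on $V$, let $\varphi_S$ be the average of $\varphi_v$ over $S$. The next proof compares such averages over the two sides of a complete bipartite subgraph. This device is standard for bounding such subgraphs \cite[Proposition 4.4.6]{BCN}. Here we apply the projection $\Pi$ to the difference.

\begin{proposition}[Splitting]\label{prop:split}
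For every fixed $\delta>0$, almost every triple satisfies
\[ w(x,y)\,w(x,z)\geq n^{-\delta}|W_x|. \]
\end{proposition}
\begin{proof}
Let $x,y\in V_0$ be adjacent, and put $O=x^{H_y}$ and $O'=y^{H_x}$. Every vertex of $O$ is adjacent to every vertex of $O'$. Indeed, if $g\in H_y$ and $g'\in H_x$, then $gg'$ maps $(x,y)$ to $(x^g,y^{g'})$, because $H$ is abelian. So $\ip{\varphi_O}{\varphi_{O'}}=\eta_1$, and distances within $O$ and within $O'$ are at most $2$. By Lemma~\ref{lem:overlap}, $\eta_2\leq\eta_1+4p$. Thus $\|\varphi_O\|^2\leq1/|O|+\eta_1+4p$, and similarly for $O'$. Since $\Pi\varphi_O=\Pi\varphi_x$ and $\Pi\varphi_{O'}=\Pi\varphi_y$,
\begin{equation}\label{eq:key}
\|\Pi\varphi_x-\Pi\varphi_y\|^2\leq\|\varphi_O-\varphi_{O'}\|^2\leq\frac1{|O|}+\frac1{|O'|}+8p\leq\frac{2w(x,y)}{L}+8p.
\end{equation}

We next show that $\Pi\varphi_x$ and $\Pi\varphi_y$ are usually far from parallel. Put $e_x=\Pi\varphi_x/\sqrt{\kappa(x)}$ for balanced $x\in V_0$, and $e_x=0$ otherwise. All inner products involved are non-negative. The mean of $\ip{\Pi\varphi_x}{\Pi\varphi_y}$ over all pairs is $K/n=n^{o(1)}p$. By Lemma~\ref{lem:kappa}, the mean of $\ip{e_x}{e_y}$ over all pairs is at most $n^{-\beta+o(1)}$. By \eqref{eq:mixing}, its mean over edges is negligible.

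Hence almost every triple has $x,y$ balanced and $\ip{e_x}{e_y}\leq1/2$. The left side of \eqref{eq:key} is then at least $\kappa(x)/2$. Since $p=o(\kappa(x))$, we obtain $w(x,y)\geq\kappa(x)L/8$. By \eqref{eq:harmonic}, almost every triple also has $w(x,z)\geq n^{-\delta/2}/\kappa(x)$. Multiplying these bounds proves the proposition.
\end{proof}

From now on we fix the constants
\[ \gamma=\beta/20\leq\alpha/60,\qquad J=\lceil24/\gamma\rceil,\qquad\delta=\gamma/(100J^2). \]

\begin{definition}
A triple $(y,x,z)\in V_0^3$ with $y\in N(x)$ and $z\in R(x)$ is \emph{good} if it satisfies \eqref{eq:G1} and the following conditions:
\begin{gather}
[W_x:(W_x\cap W_y)+(W_x\cap W_z)]\leq n^{2\delta},\label{eq:G2}\\
|x^{H_y}|,\ |y^{H_x}|\geq n^{-2\delta}/(2\eta),\label{eq:G3}\\
|x^{H_y}\cap R(z)|\leq n^{3\delta}\eta\,|x^{H_y}|.\label{eq:G4}
\end{gather}
\end{definition}

\begin{lemma}\label{lem:good}
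Almost every triple is good.
\end{lemma}
\begin{proof}
Condition \eqref{eq:G2} follows from \eqref{eq:G1} and Proposition~\ref{prop:split}. By \eqref{eq:harmonic} and Lemma~\ref{lem:kappa}, almost every triple has $w(x,z)\geq n^{-\delta}/\eta$. By \eqref{eq:G1}, $|x^{H_y}|\geq n^{-\delta}w(x,z)$. Also $|y^{H_x}|\geq|x^{H_y}|/2$. This gives \eqref{eq:G3}. For fixed $x,y$ satisfying \eqref{eq:G3},
\[ \E_{z\in R(x)}\frac{|x^{H_y}\cap R(z)|}{|x^{H_y}|}=\E_{g\in H_y}\ip{\varphi_x}{\varphi_{x^g}}\leq2n^{2\delta}\eta+2d\eta. \]
So \eqref{eq:G4} follows from Markov's inequality.
\end{proof}

\subsection{Branching}

\begin{lemma}\label{lem:c}
We have $c\geq n^{\alpha/2}$.
\end{lemma}
\begin{proof}
Suppose that $c<n^{\alpha/2}$ on a subsequence. In a good triple, any two vertices of $x^{H_y}$ are adjacent to all of $y^{H_x}$, and $|y^{H_x}|>c\geq\mu$ by \eqref{eq:G3}. So $x^{H_y}$ is a clique.

Good triples have probability $n^{-o(1)}$. Hence there are a vertex $x$, a set $Y\subseteq N(x)$ of size $n^{-o(1)}k$ and a number $M\geq2$ such that each $y\in Y$ satisfies $M\leq|x^{H_y}|<2M$ and lies in $n^{-o(1)}K$ good triples $(y,x,z)$. Let $S=x^H\cap N(x)$. Each $y\in Y$ has at least $M/2$ neighbors in $S$. Each vertex of $S$ has at most $\lambda\leq\eta k$ neighbors in $Y$. So $|S|\geq n^{-o(1)}M/\eta$.

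Fix $y\in Y$ and let $Z$ be the set of $z$ for which $(y,x,z)$ is good. For $z\in Z$, \eqref{eq:G1} gives $w(x,z)\leq2n^\delta M$, and $|z^H|\leq w(x,z)|z^H\cap R(x)|$. Thus $|Z^H|\leq2n^\delta MK$.

Now count the pairs $(x',v)\in S\times(Z^H\cap N_t(x))$ with $v\in R(x')$. If $x'=x^g$, then $Z^g\subseteq R(x')$, and at most $\eta K$ vertices of $R(x')$ lie outside $N_t(x)$. So each $x'$ is in at least $n^{-o(1)}K$ pairs. Each $v$ is in at most $c$ pairs. Hence $c\geq n^{-\delta-o(1)}/\eta\geq n^{\alpha-\delta-o(1)}$, a contradiction.
\end{proof}

For groups $U,U'$ of characters of $H$ put
\[ D(U,U')=\log_n[U+U':U\cap U']. \]
This is the usual metric on a modular lattice. For a fixed group $F$, the maps $U\mapsto U+F$ and $U\mapsto U\cap F$ preserve inclusions and do not increase indices, so they do not increase $D$.

For $\dist(y,z)=t$, let $C^*(y,z)\subseteq C(y,z)$ be the set of $x$ such that $(y,x,z)$ is good. A \emph{cluster} of $(y,z)$ is a set $S\subseteq C^*(y,z)$ with $|S|\geq n^{-\gamma}c$ and $D(W_x,W_{x'})\leq\gamma$ for all $x,x'\in S$. Let $\mathcal I=\{1,2\}$ if $\eta_1^2\leq p$, and $\mathcal I=\{1\}$ otherwise.

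\begin{lemma}\label{lem:dense}
A cluster $S$ contains at least $n^{-7\gamma}|S|^2$ ordered pairs whose distance is in $\mathcal I$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:c}, $|S|\geq n^{29\gamma}$. As $S\subseteq N(y)$, this settles the case $\eta_1^2\leq p$. Assume $p<\eta_1^2$. By Lemma~\ref{lem:overlap}, $\eta\leq2\eta_1$ and $\eta_2\leq6\eta_1^2\leq6n^{-\alpha}\eta_1$.

Let $\omega$ be the distribution of $x^g$ for uniform $x\in S$ and $g\in H_y$. It is $H_y$-invariant and supported on $N(y)$. Since $S\subseteq R(z)$, \eqref{eq:G4} gives
\begin{equation}\label{eq:omega}
\max_v\omega(v)\leq n^{3\delta}\eta/|S|\leq n^\gamma\eta_1/|S|.
\end{equation}
Fix $x_0\in S$ and put $O'=y^{H_{x_0}}\subseteq N(x_0)$. By \eqref{eq:G3}, $\|\varphi_{O'}\|^2\leq1/|O'|+\eta_1\leq n^\gamma\eta_1$.

For $x\in S$, the group $H_x\cap H_{x_0}$ has index at most $n^\gamma$ in $H_{x_0}$. So $x$ is adjacent to at least $n^{-\gamma}|O'|$ vertices of $O'$. The group $H_y$ fixes $O'$ pointwise, so the same is true of every vertex in the support of $\omega$. Hence $\ip{\varphi_\omega}{\varphi_{O'}}\geq n^{-\gamma}\eta_1$. Put $e=\E_{x\in S}\,\omega(N(x))$. By invariance, $e$ is the probability that two independent samples from $\omega$ are adjacent. The Cauchy--Schwarz inequality gives
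\[ n^{-3\gamma}\eta_1\leq\|\varphi_\omega\|^2\leq\max_v\omega(v)+e\eta_1+\eta_2. \]
By \eqref{eq:omega} it follows that $e\geq n^{-3\gamma}/2$. Applying Cauchy--Schwarz again,
\[ \E_{x,x'\in S}\,\omega(N(x)\cap N(x'))\geq e^2\geq n^{-6\gamma}/4. \]
Equal pairs contribute at most $1/|S|$ to this mean. Pairs at distance $2$ contribute at most $\mu\max_v\omega(v)\leq n^{2\gamma-\alpha}$, because $\mu\leq c\leq n^\gamma|S|$. Both terms are $o(n^{-6\gamma})$. So the proportion of adjacent pairs is at least $n^{-7\gamma}$.
\end{proof}

\begin{proposition}[Branching]\label{prop:branch}
Among the pairs $(y,z)$ at distance $t$, the proportion having a cluster is negligible.
\end{proposition}
\begin{proof}
Call $x,x'\in V_0$ \emph{close} if $D(W_x,W_{x'})\leq\gamma$. Let $e_x=|W_x|^{-1/2}\mathbf 1_{W_x}$ for $x\in V_0$, and $e_x=0$ otherwise. These are non-negative functions on the character group, and close pairs have $\ip{e_x}{e_{x'}}\geq n^{-\gamma}$. By \eqref{eq:L} and \eqref{eq:beta}, the mean of $\ip{e_x}{e_{x'}}$ over all pairs is at most $n^{\alpha/2}/L+n^{-\beta}\leq2n^{-\beta}$. By \eqref{eq:mixing} and \eqref{eq:xij}, for $i=1,2$ the proportion of close pairs among the pairs at distance $i$ is at most $f=3n^{\gamma-\beta}$.

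Count the quadruples $(y,z,x,x')$ such that $\dist(y,z)=t$ and $x,x'\in C(y,z)$ are close with distance in $\mathcal I$. By Lemma~\ref{lem:triangle}, adjacent pairs give at most $fnk\cdot Kc$ quadruples. If $2\in\mathcal I$, then $\eta_2\leq6p$, and pairs at distance $2$ give at most $fnk_2\cdot\mu K\eta_2\leq6fnkKc$. By \eqref{eq:kt}, the total is at most $14fnk_tc^2$.

By Lemma~\ref{lem:dense}, a pair $(y,z)$ with a cluster lies in at least $n^{-9\gamma}c^2$ quadruples. So the proportion of such pairs is at most $14fn^{9\gamma}=42n^{-\beta/2}$.
\end{proof}

Let $(y,x,z)$ be good and $v\in\{y,z\}$. We say that the triple is \emph{spread at $v$} if at most $n^{-\gamma/3}c$ vertices $x'\in C^*(y,z)$ satisfy $D(W_x\cap W_v,W_{x'}\cap W_v)\leq\gamma/10$.

\begin{lemma}\label{lem:spread}
Almost every triple is good and is spread at $y$ or at $z$.
\end{lemma}
\begin{proof}
Fix a pair $(y,z)$ at distance $t$ with no cluster, and let $v\in\{y,z\}$. Consider the groups $W_x\cap W_v$ for those $x\in C^*(y,z)$ whose triples are not spread at $v$. A maximal family of them with pairwise distances greater than $\gamma/5$ has at most $n^{\gamma/3}$ members, since the balls of radius $\gamma/10$ around its members are disjoint. So these $x$ fall into at most $n^{\gamma/3}$ classes, within each of which the groups $W_x\cap W_v$ are at distance at most $2\gamma/5$.

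Hence the $x$ whose triples are spread at neither end fall into at most $n^{2\gamma/3}$ classes. By \eqref{eq:G2}, within a class $D(W_x,W_{x'})\leq4\gamma/5+4\delta\leq\gamma$. No class is a cluster, so there are at most $n^{-\gamma/3}c$ such $x$. Now apply Lemma~\ref{lem:good} and Proposition~\ref{prop:branch}.
\end{proof}

\subsection{Growth}

\begin{proof}[Proof of Theorem~\ref{thm:general}, part 1]
By Lemma~\ref{lem:spread}, after passing to a subsequence, one of the events ``good and spread at $y$'' and ``good and spread at $z$'' has probability at least $(1/2-o(1))\sigma^3$. Put $s=1$ in the first case and $s=t-1$ in the second. In the second case we write triples in reverse order. So in both cases a triple $(v,x,v')$ has $v\in N_s(x)$ and $v'\in N_{t-s}(x)$, and ``spread'' will mean good and spread at $v$. Condition \eqref{eq:G2} is unchanged by reversal.

Choose $x_0$ uniformly. For $j=1,\dots,J$ choose $x_j\in N_s(x_{j-1})$ and then $z_j\in N_{t-s}(x_j)$ uniformly. Every outcome has probability $n^{-1}(kK)^{-J}$. Put
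\[ Z_j=W_{z_j},\qquad F_j=W_{x_0}+Z_1+\dots+Z_j. \]
Let $\mathcal E$ be the event that the following all hold.
\begin{enumerate}
\item All $2J+1$ vertices lie in $V_0$.
\item The triples $(x_{j-1},x_j,z_j)$, $1\leq j\leq J$, and $(x_{j+1},x_j,z_j)$, $1\leq j<J$, are good.
\item $|Z_j\cap F_{j-1}|\leq n^\delta$ for $1\leq j\leq J$.
\item At least $J/4$ of the triples $(x_{j-1},x_j,z_j)$ are spread.
\end{enumerate}

\noindent\textbf{Step 1.} \emph{We have $\Pr[\mathcal E]\geq n^{-o(1)}$.}
Each triple in condition 2 is distributed as a random triple, and the other vertices can be generated outwards from it. Each vertex is uniform, so it is balanced except with negligible probability. Therefore condition 1 has probability $(1+o(1))\sigma^{2J+1}$. For the same reason, given condition 1, each triple $(x_{j-1},x_j,z_j)$ is spread with probability at least $1/2-o(1)$. So, given condition 1, condition 4 holds with probability at least $1/3-o(1)$.

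By Lemma~\ref{lem:good}, the probability that condition 1 holds and condition 2 fails is negligible. Given the choices before step $j$, each vertex of $N_t(x_{j-1})$ occurs as $z_j$ with probability at most $1/k_t=n^{-1+o(1)}$. By Lemma~\ref{lem:ind}, the probability that conditions 1 and 2 hold and condition 3 fails is negligible. This proves the claim.

\medskip
\noindent\textbf{Step 2.} \emph{The vertices $x_0,z_1,\dots,z_J,x_J$ almost determine the groups $W_{x_j}\cap W_{x_{j+1}}$.}
Put $P_j=W_{x_j}\cap W_{x_{j+1}}$ for $0\leq j<J$, and $P_J=W_{x_J}$. Define
\[ \Psi_j(U)=(U+Z_j)\cap F_{j-1},\qquad Q_J=W_{x_J},\qquad Q_{j-1}=\Psi_j(Q_j). \]
The $Q_j$ depend only on $x_0,z_1,\dots,z_J,x_J$, and the maps $\Psi_j$ do not increase $D$. We claim that on $\mathcal E$,
\begin{equation}\label{eq:decode}
D(P_j,Q_j)\leq\gamma/20\qquad\text{for all }j.
\end{equation}
By \eqref{eq:G2}, both $P_{j-1}+Z_j$ and $P_j+Z_j$ have index at most $n^{2\delta}$ in $W_{x_j}+Z_j$. This has two consequences. First, $D(\Psi_j(P_j),\Psi_j(P_{j-1}))\leq4\delta$. Second, $[W_{x_j}+F_j:F_j]\leq n^{2j\delta}$ by induction on $j$. So $P'=P_{j-1}\cap F_{j-1}$ is within $2(J-1)\delta$ of $P_{j-1}$. By the modular law, $\Psi_j(P')=P'+(Z_j\cap F_{j-1})$, which is within $\delta$ of $P'$ by condition 3. The triangle inequality along
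\[ \Psi_j(Q_j),\quad\Psi_j(P_j),\quad\Psi_j(P_{j-1}),\quad\Psi_j(P'),\quad P',\quad P_{j-1} \]
gives $D(Q_{j-1},P_{j-1})\leq D(Q_j,P_j)+5J\delta$. Since $Q_J=P_J$ and $5J^2\delta=\gamma/20$, this proves \eqref{eq:decode}.

\medskip
\noindent\textbf{Step 3.} \emph{We have $\Pr[\mathcal E]\leq n^{-1+o(1)}$.}
We count the outcomes in $\mathcal E$. There are at most $2^Jn^{J+2}$ choices for $x_0,z_1,\dots,z_J,x_J$ and the set of indices $j$ for which $(x_{j-1},x_j,z_j)$ is spread. These choices fix the groups $Q_j$. Given $x_{j-1}$, the vertex $x_j$ has at most $c$ possible values, since it lies on a geodesic of length $t$ from $x_{j-1}$ to $z_j$, next to a prescribed end. By \eqref{eq:decode}, any two possible values give groups $P_{j-1}$ at distance at most $\gamma/10$. So at a spread index there are at most $n^{-\gamma/3}c$ possible values. Using \eqref{eq:kt} and $\gamma J\geq24$, we obtain
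\[ \Pr[\mathcal E]\leq\frac{2^Jn^{J+2}c^Jn^{-\gamma J/12}}{n(kK)^J}\leq2^J\Big(\frac n{k_t}\Big)^Jn^{1-\gamma J/12}\leq n^{-1+o(1)}. \]
This contradicts Step 1.
\end{proof}

\section{The full automorphism group}\label{sec:full}

\subsection{Reduction to abelian subgroups}

We use the following facts.
\begin{itemize}
\item A solvable group $G$ with Fitting subgroup $F$ satisfies $|G|\leq|F|^{13/4}$. This is the P\'alfy--Wolf bound \cite[Theorem 3.5]{MW} for the faithful, completely reducible action of $G/F$ on $F/\Phi(G)$.
\item (CFSG) A nonabelian simple group $T$ is generated by two elements, so $|\Aut(T)|\leq|T|^2$. Unless $T$ is alternating of degree at least $7$, it has a Sylow subgroup of order at least $|T|^{c_0}$, where $c_0>0$ is an absolute constant.
\item (Kempe, Pyber, Shalev \cite[Theorem A]{KPS}) If every non-identity element of a permutation group of degree $N$ moves at least $\log N$ points, then the group has order at most $2^{10N}$.
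\end{itemize}

\begin{proposition}\label{prop:reduction}
Fix $\alpha,C>0$. Let $G$ be a permutation group of degree $n\geq4$ whose non-identity elements fix at most $n^{1-\alpha}$ points and whose abelian subgroups have order at most $n^C$. Then $G$ has a base of size $O(\log\log n)$, where the implied constant depends only on $\alpha$ and $C$.
\end{proposition}
\begin{proof}
A non-identity element fixes $b$ random points with probability at most $n^{-\alpha b}$. The union bound gives the following.
\begin{itemize}
\item[$(*)$] For every nonempty $E\subseteq G$ there are at most $1+\alpha^{-1}\log_n|E|$ points whose pointwise stabilizer contains no non-identity element of $E$.
\end{itemize}
Let $1\neq B\leq G$ be solvable. The last nontrivial term of its derived series is abelian. Applying $(*)$ to it, we see that the stabilizer in $B$ of $O(1)$ suitable points has smaller derived length. So if $B$ has derived length $\ell$, then $\log|B|=O(\ell\log n)$. If $B$ is nilpotent, its class is at most $\log|B|$, and so $\ell\leq1+\log\log|B|$. Put $Y=\log n\log\log n$. We conclude that $\log|B|=O(Y)$ for nilpotent $B$, and hence for all solvable $B\leq G$.

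Let $S$ be the solvable radical of $G$. If $G=S$, we are done by $(*)$. Otherwise let $T_1\times\dots\times T_r$ be the socle of $G/S$. Call $T_i$ \emph{large} if it is alternating of degree $m_i\geq7$. A large factor has an abelian subgroup of order $3^{\lfloor m_i/3\rfloor}$. Choose such a subgroup in each large factor, and a Sylow subgroup of order at least $|T_i|^{c_0}$ in each of the others. The preimage of their product in $G$ is solvable, so
\[ \sum_{T_i\text{ large}}m_i+\sum_{T_i\text{ not large}}\log|T_i|=O(Y). \]
Let $\Omega$ consist of the factors $T_i$ together with the $m_i$ subgroups of index $m_i$ in each large factor. Then $N=|\Omega|=O(Y)$, and $G$ acts on $\Omega$ by conjugation. Let $G_0$ be the kernel. The group $G_0/S$ normalizes all factors and centralizes the large ones. The socle of $G/S$ has trivial centralizer, so $G_0/S$ embeds in the product of the groups $\Aut(T_i)$ over the remaining factors. Hence $\log|G_0|=O(Y)$.

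At most $|G_0|N^{2\log N}=2^{O(Y)}$ elements of $G$ move at most $\log N$ points of $\Omega$. By $(*)$, the stabilizer $G_1$ of $O(\log\log n)$ suitable points contains none of them except the identity. So $G_1$ acts faithfully on $\Omega$, and $|G_1|\leq2^{10N}=2^{O(Y)}$. Applying $(*)$ to $G_1$ completes the base.
\end{proof}

\subsection{Proofs of the main theorems}

By increasing $C$, we may assume in each proof that $n$, and hence $k$, is large.

\begin{proof}[Proof of Theorem~\ref{thm:general}, part 2]
By Theorem~\ref{thm:gap}, \eqref{eq:entries} and $n\leq k^{d+1}$, there is $\alpha=\alpha(d,\varepsilon)>0$ with $\xi+\max(\lambda,\mu)\leq kn^{-\alpha}$. By Lemma~\ref{lem:babai} and part 1, the group $\Aut(X)$ satisfies the assumptions of Proposition~\ref{prop:reduction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primitive}]
A primitive graph of diameter at least $3$ is not bipartite. Let $\varepsilon'=\min(\varepsilon,\varepsilon_d)/4$, with $\varepsilon_d$ from Theorem~\ref{thm:mu}. If $\lambda\leq k^{1-\varepsilon'}$, apply Theorem~\ref{thm:general}. Otherwise $m=\lceil k/(\lambda+1)\rceil$ satisfies $2\leq m\leq2k^{\varepsilon'}\leq k^\varepsilon$, and
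\[ \tfrac12m(m+1)\mu\leq4k^{1-2\varepsilon'}\leq\lambda. \]
By Proposition~\ref{prop:metsch}, $X$ is geometric with smallest eigenvalue $-m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:srg}]
As $k<n/2$, the graph is not complete multipartite. So it is primitive of diameter $2$, and in particular not bipartite. Also $\mu=kb_1/(n-k-1)\leq2k^{1-\varepsilon}$. If $\lambda\leq k^{1-\varepsilon/4}$, apply Theorem~\ref{thm:general}. Otherwise $m=\lceil k/(\lambda+1)\rceil\leq2k^{\varepsilon/4}$ and $m^2\mu=o(\lambda)$. By Proposition~\ref{prop:metsch} the smallest eigenvalue is $-m\geq-k^\varepsilon$. The other nontrivial eigenvalue is $\theta=\lambda-\mu+m$. Neumaier \cite{Neumaier} proved that a primitive strongly regular graph with integral smallest eigenvalue $-m$ and $\theta+1>\frac12m(m-1)(\mu+1)$ is a Steiner graph or a Latin square graph. This inequality holds here.
\end{proof}

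\begin{thebibliography}{99}
\small
\bibitem{Babai1} L. Babai, On the automorphism groups of strongly regular graphs I, \emph{Proc. ITCS} 2014, 359--368.
\bibitem{Babai2} L. Babai, On the automorphism groups of strongly regular graphs II, \emph{J. Algebra} 421 (2015), 560--578.
\bibitem{BW} L. Babai, J. Wilmes, Asymptotic Delsarte cliques in distance-regular graphs, \emph{J. Algebraic Combin.} 43 (2016), 771--782.
\bibitem{BCN} A. E. Brouwer, A. M. Cohen, A. Neumaier, \emph{Distance-Regular Graphs}, Springer, 1989.
\bibitem{Cameron} P. J. Cameron, Finite permutation groups and finite simple groups, \emph{Bull. London Math. Soc.} 13 (1981), 1--22.
\bibitem{DKT} E. R. van Dam, J. H. Koolen, H. Tanaka, Distance-regular graphs, \emph{Electron. J. Combin.} (2016), DS22.
\bibitem{DGMN} R. Dbouk, J. Germany, A. E. Mouawad, S. Najem, Probing the symmetries of strongly regular graphs and a resolution of two conjectures of Babai, arXiv:2612.24914.
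\bibitem{DGS} P. Delsarte, J. M. Goethals, J. J. Seidel, Spherical codes and designs, \emph{Geom. Dedicata} 6 (1977), 363--388.
\bibitem{JKT} A. Juri\v si\'c, J. Koolen, P. Terwilliger, Tight distance-regular graphs, \emph{J. Algebraic Combin.} 12 (2000), 163--197.
\bibitem{KPS} J. Kempe, L. Pyber, A. Shalev, Permutation groups, minimal degrees and quantum computing, \emph{Groups Geom. Dyn.} 1 (2007), 553--584.
\bibitem{Kivva1} B. Kivva, On the spectral gap and the automorphism group of distance-regular graphs, arXiv:1912.10571.
\bibitem{Kivva2} B. Kivva, A characterization of Johnson and Hamming graphs and proof of Babai's conjecture, arXiv:1912.11427.
\bibitem{KB} J. H. Koolen, S. Bang, On distance-regular graphs with smallest eigenvalue at least $-m$, arXiv:0908.2017.
\bibitem{KP} J. H. Koolen, J. Park, Distance-regular graphs with large $a_1$ or $c_2$, arXiv:1008.1209.
\bibitem{Liebeck} M. W. Liebeck, On minimal degrees and base sizes of primitive permutation groups, \emph{Arch. Math.} 43 (1984), 11--15.
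\bibitem{LK} C. Lv, J. H. Koolen, On the characterization of geometric distance-regular graphs, arXiv:2601.10330.
\bibitem{MW} O. Manz, T. R. Wolf, \emph{Representations of Solvable Groups}, Cambridge University Press, 1993.
\bibitem{Miller} G. L. Miller, On the $n^{\log n}$ isomorphism technique, \emph{Proc. STOC} 1978, 51--58.
\bibitem{Neumaier} A. Neumaier, Strongly regular graphs with smallest eigenvalue $-m$, \emph{Arch. Math.} 33 (1979), 392--400.
\bibitem{Novotny} T. Novotn\'y, The Weisfeiler--Leman dimension of strongly regular graphs, arXiv:2612.29404.
\bibitem{PKM} J. Park, J. H. Koolen, G. Markowsky, There are only finitely many distance-regular graphs with valency $k$ at least three, fixed ratio $k_2/k$ and large diameter, arXiv:1012.2632.
\bibitem{PS} L. Pyber, S. V. Skresanov, On the automorphism group of a distance-regular graph, arXiv:2312.00383.
\bibitem{SW} X. Sun, J. Wilmes, Structure and automorphisms of primitive coherent configurations, arXiv:1510.02195.
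\end{thebibliography}

\end{document}
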